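# Lower bounds for moments of the Dedekind zeta functions of triquadratic fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The conjectures of Keating and Snaith [14], refined by Conrey, Farmer, Keating, Rubinstein and Snaith [2], predict the size of the moments of central values in a family of $L$-functions. The predicted lower bounds are known in many cases. Rudnick and Soundararajan [17], [18] derived them from the first moment twisted by a short Dirichlet polynomial. Radziwiłł and Soundararajan [15] and Heap and Soundararajan [11] extended the method to all positive real moments, and Gao [6] treated the small moments of quadratic Dirichlet $L$-functions. For recent work on more general $L$-functions along the critical line, or localised near its centre, see [8], [9] and [20].

At the central point itself, these methods begin with the first moment of the whole $L$-function, and so they need the conductor to be small in terms of the size of the family. In this paper we prove the conjectured lower bounds in families where this first moment is not available.

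Our main example is the set $\mathcal F(D)$ of triquadratic fields, that is, Galois extensions $K/\mathbb Q$ with group $(\mathbb Z/2\mathbb Z)^3$, of discriminant at most $D$. By Wright [21], $|\mathcal F(D)|\asymp D^{1/4}(\log D)^6$. The quotient $\zeta_K(s)/\zeta(s)$ is a product of seven quadratic Dirichlet $L$-functions. These should behave like independent members of a symplectic family, which leads to the prediction
$$\sum_{K\in\mathcal F(D)}|\zeta_K(\tfrac12)|^k\sim C(k)\,|\mathcal F(D)|\,(\log D)^{7k(k+1)/2}.$$
We know of no $k>0$ for which this has been proved.

**Theorem 1.** *For every real $k>0$ and all large $D$,*
$$\sum_{K\in\mathcal F(D)}|\zeta_K(\tfrac12)|^k\gg_k|\mathcal F(D)|\,(\log D)^{7k(k+1)/2}.$$
*Moreover $\zeta_K(\frac12)\ne0$ for a positive proportion of the fields in $\mathcal F(D)$.*

Soundararajan [19] proved that $L(\frac12,\chi_{8d})\neq0$ for at least $7/8$ of the odd square-free $d>0$. Such a result does not directly give the second assertion. The quadratic subfields of a typical $K$ have discriminants with about $4\log\log D$ prime factors, and these form a set of density zero.

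Theorem 1 comes from a more general statement. For odd $d>0$ write $\chi_d(n)=(\frac nd)$. Call $\mathbf m=(m_1,\dots,m_r)$ *admissible* if the $m_i$ are pairwise coprime square-free integers, greater than $1$ and congruent to $1 \pmod 4$. Given subsets $S_1,\dots,S_J$ of $\{1,\dots,r\}$, put $d_j=\prod_{i\in S_j}m_i$. The resulting families are quadratic analogues of the toroidal families of Fouvry, Kowalski and Michel [5].

**Theorem 2.** *Suppose that $|S_j|\ge3$ for all $j$, and that $|S_i\cap S_j|\le2$ for $i\ne j$. Let $k_1,\dots,k_J\geq0$ be real. Then for large $Y$*
$$\sum_{m_1\cdots m_r\le Y}\ \prod_{j=1}^J|L(\tfrac12,\chi_{d_j})|^{k_j}\gg Y(\log Y)^{r-1+\sum_jk_j(k_j+1)/2},$$
*where the sum is over the admissible $\mathbf m$ for which none of the $J$ central values vanishes.*

For instance, the $S_j$ may be all the three-element subsets. The family then has $Y^{1+o(1)}$ members, while the conductor is as large as $Y^{(r-1)(r-2)/2}$.

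As in [17] and [18], we weight the family by a short Dirichlet polynomial and compare a first moment with a higher one. Our polynomials are truncated Euler products of the kind used in [10], [11] and [16]. The difference is that we treat the factors one at a time, remembering of the earlier factors only the set on which they are large. We must then average the next factor over a set about which almost nothing is known. This is done by a Cauchy–Schwarz argument familiar from the work of Gowers [7], followed by Heath-Brown's large sieve [12].

For multiquadratic fields of degree $16$ or more, further applications of Cauchy–Schwarz would be needed, and the resulting polynomials are too long for the large sieve. We prove nothing about those fields.

## 2. Proof of Theorem 1

We apply Theorem 2 with $r=J=7$, indexing both the variables and the sets by the non-zero vectors of $\mathbb F_2^3$. Put $S_\omega=\{v:\omega\cdot v=1\}$. Each of these sets has four elements, and any two of them have two in common.

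If $\mathbf m$ is admissible and $\omega\neq\omega'$, then $d_\omega d_{\omega'}$ is $d_{\omega+\omega'}$ times a square. Hence the fields $\mathbb Q(\sqrt{d_\omega})$ are the seven quadratic subfields of a triquadratic field $K$. Its discriminant is $\prod_\omega d_\omega=(\prod_vm_v)^4$, and
$$\zeta_K(\tfrac12)=\zeta(\tfrac12)\prod_\omega L(\tfrac12,\chi_{d_\omega}).$$
The $d_\omega$ determine $\mathbf m$, so each field arises from at most $|GL_3(\mathbb F_2)|$ tuples. Take $Y=D^{1/4}$, and recall that $\zeta(\frac12)\ne0$. The choice $k_\omega=k$ gives the first assertion, and $k_\omega=0$ gives the second.

## 3. Proof of Theorem 2

Implied constants may depend on $r$, the $S_j$, the $k_j$ and $\epsilon$. The letter $C$ denotes a large constant, independent of $\epsilon$, which may change from line to line. Later we shall choose small constants $\theta_1,\dots,\theta_J>0$, and $Y$ is always large in terms of these. Put $\theta_0=\min_j\theta_j$.

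Let $X_1,\dots,X_r$ be powers of $2$ with
$$X_i^{\theta_0/6}\le X_{i+1}\le X_i^{\theta_0/3},\qquad 2^{-r-1}Y<X_1\cdots X_r\le2^{-r}Y.$$
There are $\gg_{\theta_0}(\log Y)^{r-1}$ such choices, and we work with one of them. Fix a smooth function $0\le\Phi\le1$, supported in $(1,2)$ and not identically zero. Let $\tilde\Phi$ be its Mellin transform, and write $\Phi(\mathbf m)=\prod_i\Phi(m_i/X_i)$.

Let $\chi$ be completely multiplicative with values in $[-1,1]$. By a *Dirichlet polynomial of length $N$* we mean a sum $\sum_{n\le N}c(n)\chi(n)/\sqrt n$ with $c(n)\ll N^\epsilon$. Put $L_y(s,\chi)=\prod_{p\le y}(1-\chi(p)p^{-s})^{-1}$. With $I_i=(y^{2^{-i-1}},y^{2^{-i}}]$ for $i\ge0$, define
$$A_\kappa(\chi;y,R)=\prod_{i\ge0}\ \sum_{\substack{p\mid n\Rightarrow p\in I_i\\ \Omega(n)\le R+i}}\frac{\tau_\kappa(n)\chi(n)}{\sqrt n},$$
where $\tau_\kappa(n)$ is the $n$-th coefficient of $\zeta(s)^\kappa$. This is a Dirichlet polynomial of length $y^{2R+2}$ which imitates $L_y(\frac12,\chi)^\kappa$.

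Let $R_0$ be a large integer, independent of the $\theta_j$, and define $y_0$ by $y_0^{J(4R_0+4)}=X_r^{\theta_0/32}$. Our weight is
$$W=W_1\cdots W_J,\qquad W_j=A_{k_j/2}(\chi_{d_j};y_0,R_0)^2.$$
Its total length and the sum of the absolute values of its terms are both at most $X_r^{\theta_0/32}$. With sums over admissible $\mathbf m$, put
$$S=\sum_{\mathbf m}\Phi(\mathbf m)W,\qquad\langle F\rangle=\frac1S\sum_{\mathbf m}\Phi(\mathbf m)WF.$$
We call $\langle 1_{\mathcal A}\rangle$ the *measure* of a set $\mathcal A$ of tuples. Finally, if $a$ is the least element of $S_j$, we put $y_j=X_a^{\theta_j}$ and
$$M_j=A_{-1}\big(\chi_{d_j};y_j,\lceil\theta_j^{-1/8}\rceil\big).$$

We shall prove the following for suitable $\theta_j$ and some constant $\delta>0$.

(i) $S\gg_{\theta_0} X_1\cdots X_r(\log Y)^{\sum_jk_j(k_j+1)/2}$.

(ii) On a set of measure at least $\delta$, we have $|L(\frac12,\chi_{d_j})M_j|\ge1$ for every $j$.

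(iii) Outside a set of measure at most $\delta/2$, we have $W_j|M_j|^{k_j}\ll_{\theta_0,\delta}1$ for every $j$.

By (ii) and (iii), there is a set of measure at least $\delta/2$ on which the central values are non-zero and $\prod_j|L(\frac12,\chi_{d_j})|^{k_j}\gg W$. Theorem 2 then follows from (i) on summing over the choices of the $X_i$.

We first study $A_\kappa$ for a random $\chi$.

**Lemma 3.1.** *Let $y$ be large, and put $P_i=\sum_{p\in I_i}\chi(p)/\sqrt p$. Then*
$$A_\kappa(\chi;y,R)=L_y(\tfrac12,\chi)^\kappa\prod_i(1+\varepsilon_i),\qquad\varepsilon_i\ll(\tfrac45)^{R+i}\exp(C|P_i|).\tag{3.1}$$
*Suppose that the $\chi(p)$ are independent random variables with $|\mathbb E\chi(p)|\le b/\sqrt p$. Let $\nu\geq1$ and $|\mathrm{Re}\,s|\le1/\log y$, and put $\lambda=|s|\log y$. Then*
$$\Big\|\frac{A_\kappa(\chi;y,R)}{L_y(\frac12,\chi)^\kappa}-1\Big\|_\nu\ll(\tfrac45)^R,\qquad\Big\|\frac{L_y(\frac12+s,\chi)}{L_y(\frac12,\chi)}-1\Big\|_\nu\ll\lambda(1+\lambda)^C.$$
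*The constants depend only on $\kappa$, $b$ and $\nu$.*

*Proof.* The $i$-th factor of $A_\kappa$ is the Taylor polynomial of degree $R+i$ of $F_i(z)=\prod_{p\in I_i}(1-z\chi(p)/\sqrt p)^{-\kappa}$, evaluated at $z=1$. Since $\sum_{p\in I_i}1/p\ll1$, we have $F_i(z)/F_i(1)\ll\exp(C|P_i|)$ for $|z|=5/4$. Cauchy's estimate gives (3.1).

In the random case, Hoeffding's lemma gives, for real $c_p$,
$$\mathbb E\exp\Big(\sum_p\frac{c_p\chi(p)}{\sqrt p}\Big)\le\exp\Big(\sum_p\frac{b|c_p|+c_p^2/2}p\Big).\tag{3.2}$$
Thus $\|\varepsilon_i\|_\nu\ll(4/5)^{R+i}$. By independence $\|\prod(1+\varepsilon_i)-1\|_\nu\le\prod(1+\|\varepsilon_i\|_\nu)-1$, and the first estimate follows.

The logarithm of the second quotient is
$$\Xi=\sum_{p\le y}\frac{\chi(p)(p^{-s}-1)}{\sqrt p}+O\Big(\sum_{p\le y}\frac{|p^{-s}-1|}p\Big).$$
Here $p^{-s}-1\ll\min(1,|s|\log p)$, and so
$$\sum_{p\le y}\frac{|p^{-s}-1|}p\ll\log(1+\lambda),\qquad\sum_{p\le y}\frac{|p^{-s}-1|^2}p\ll\lambda^2.\tag{3.3}$$
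By (3.2), $\|\Xi\|_{2\nu}\ll\lambda$ and $\|\exp|\Xi|\|_{2\nu}\ll(1+\lambda)^C$. It remains to use $|\exp\Xi-1|\le|\Xi|\exp|\Xi|$. ∎

We apply the lemma in the following way. Suppose that some or all of the $\chi_{d_j}$ are replaced by random completely multiplicative functions $\mathbb Y_j$. Assume that the vectors $(\mathbb Y_j(p))_j$ have mean zero and are independent for different $p$. Let $\mathbb W$ be the product of the corresponding $W_j$, and let $\mathbb W_0=\prod_jL_{y_0}(\frac12,\mathbb Y_j)^{k_j}$. Jensen's inequality gives $\mathbb E\mathbb W_0\ge1$.

From now on, $\|\cdot\|_\nu$ refers to the probability measure with density $\mathbb W_0/\mathbb E\mathbb W_0$. Under this measure different primes are still independent, and $\mathbb Y_j(p)$ has mean $O(p^{-1/2})$. Lemma 3.1 therefore gives $\|\mathbb W/\mathbb W_0-1\|_2\le\frac12$ if $R_0$ is large. Hence, for every random variable $F$,
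$$\mathbb E\mathbb W\ge\tfrac12\mathbb E\mathbb W_0\ge\tfrac12,\qquad\mathbb E(\mathbb W|F|)\le3\|F\|_2\,\mathbb E\mathbb W.\tag{3.4}$$

We can now prove (i). If we also allow $m_i=1$, the series $\sum_{\mathbf m}\prod_i\chi_{m_i}(n_i)m_i^{-w_i}$ is the average, over the $2^r$ choices of sign, of
$$\prod_{p>2}\Big(1+\sum_i\Big(\frac{\pm n_i}p\Big)p^{-w_i}\Big).$$
Let $\psi_n$ be the primitive character attached to $\mathbb Q(\sqrt n)$, which is trivial if $n$ is a square. The product above equals $\prod_iL(w_i,\psi_{\pm n_i})$ times a function which is holomorphic and $\ll(n_1\cdots n_r)^\epsilon$ for $\mathrm{Re}\,w_i\ge\frac34$. Using Mellin inversion and moving the lines to $\frac34$ one at a time, we obtain
$$\sum_{\mathbf m}\Phi(\mathbf m)\prod_i\chi_{m_i}(n_i)=cX_1\cdots X_r\Big(\mathbb E\prod_i\mathbb X_i(n_i)+O(n_1\cdots n_rX_r^{-1/5})\Big)$$
with $c>0$. In this model different primes are independent. At an odd prime at most one $\mathbb X_i(p)$ vanishes, each doing so with probability $1/(p+r)$. All other values, including those at $2$, are independent uniform signs.

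Put $\mathbb Y_j=\prod_{i\in S_j}\mathbb X_i$. Since $W$ is short, (3.4) gives $S\gg X_1\cdots X_r\,\mathbb E\mathbb W_0$. For $i\neq j$ we have $\mathbb E\,\mathbb Y_i(p)\mathbb Y_j(p)=0$, and so
$$\mathbb E\mathbb W_0=\prod_{p\le y_0}\Big(1+\sum_j\frac{k_j(k_j+1)}{2p}+O(p^{-3/2})\Big).$$
This proves (i).

For (ii) and (iii) we need two results of Heath-Brown [12, Theorems 1 and 2]. The first is
$$\sum_{m\le M}\Big|\sum_{n\le N}a_n\Big(\frac nm\Big)\Big|^2\ll(MN)^\epsilon(M+N)\sum_n|a_n|^2,\tag{3.5}$$
where $m$ and $n$ are odd and square-free. Even square-free $n$ may be included by treating them separately, and by duality the two variables may exchange roles. The second is
$$\sum_\psi|L(s,\psi)|^4\ll(Q|s|)^{1+\epsilon}\qquad(\mathrm{Re}\,s\ge\tfrac12),\tag{3.6}$$
where $\psi$ runs over the primitive quadratic characters of conductor at most $Q$.

For even $q$, let $\mathcal D_q$ be the set of positive square-free $x\equiv1\pmod4$ coprime to $q$. Let $\mathbb X$ be completely multiplicative, with independent symmetric values $\mathbb X(p)\in\{0,\pm1\}$. We let $\mathbb X(p)$ vanish with probability $1/(p+1)$ if $p\nmid q$, and never if $p\mid q$. Put $c_q=\frac1{2\zeta(2)}\prod_{p\mid q}\frac p{p+1}$.

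**Lemma 3.2.** *If $P$ is a Dirichlet polynomial of length $N\le X$, then*
$$\sum_{x\in\mathcal D_q}\Phi(x/X)P(\chi_x)=c_q\tilde\Phi(1)X\,\mathbb EP(\mathbb X)+O\big((XN)^{1/2}(qX)^\epsilon\big).$$

*Proof.* We have
$$\sum_{x\in\mathcal D_q}\frac{\chi_x(n)}{x^w}=\frac1{2\zeta(2w)}\sum_\pm L(w,\psi_{\pm n})\prod_{p\mid qn}\frac{1-\psi_{\pm n}(p)p^{-w}}{1-p^{-2w}}.\tag{3.7}$$
In $\mathrm{Re}\,w>\frac12$ the only possible pole is at $w=1$, with residue $c_q\mathbb E\mathbb X(n)$. Use Mellin inversion and move the line to $\mathrm{Re}\,w=\frac12+\epsilon$. There (3.6) gives $\sum_{n\le N}n^{-1/2}|L(w,\psi_{\pm n})|\ll N^{1/2+\epsilon}|w|$, and the lemma follows. ∎

We also need a twisted second moment. For square-free $d\equiv1\pmod 4$ with $d>1$, put
$$\Lambda(s,d)=\gamma(s)d^{s/2}L(\tfrac12+s,\chi_d),\qquad\gamma(s)=\pi^{-s/2}\cos\Big(\frac{\pi s}4\Big)\frac{\Gamma(\frac14+\frac s2)}{\Gamma(\frac14)}.$$
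Then $\Lambda$ is even in $s$, and $(1+|s|)^{-1}\ll|\gamma(s)|\ll1$ for $|\mathrm{Re}\,s|\le0.4$.

Let $e>1$ be a square-free divisor of $q$ with $e\equiv1\pmod4$, and let $\mathbb Y=\chi_e\mathbb X$. For $\mathrm{Re}\,\alpha,\mathrm{Re}\,\beta>0$ define
$$\mathcal R(\alpha,\beta;l)=\sum_{n_1,n_2\geq1}\frac{\mathbb E\,\mathbb X(l)\mathbb Y(n_1n_2)}{n_1^{1/2+\alpha}n_2^{1/2+\beta}}.$$
This is an Euler product. For $\mathrm{Re}\,\alpha,\mathrm{Re}\,\beta>-0.1$, its factor at $p\nmid el$ is that of $\zeta(1+2\alpha)\zeta(1+2\beta)\zeta(1+\alpha+\beta)$ times $1+O(p^{-3/2})$. This continues $\mathcal R$ meromorphically to that region.

The next formula is a variant of those in [19] and [3], with a weak error term but with the uniformity in $e$ and $q$ that we require. We prove it by the method of multiple Dirichlet series, as in [4] and [1].

**Lemma 3.3.** *If $|\mathrm{Re}\,\alpha|,|\mathrm{Re}\,\beta|\le0.01$ and $\alpha\beta(\alpha^2-\beta^2)\ne0$, then*
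$$\sum_{x\in\mathcal D_q}\Phi\Big(\frac xX\Big)\chi_x(l)\Lambda(\alpha,ex)\Lambda(\beta,ex)=c_qX\sum_{\substack{\alpha'=\pm\alpha\\ \beta'=\pm\beta}}\tilde\Phi\Big(1+\frac{\alpha'+\beta'}2\Big)(eX)^{\frac{\alpha'+\beta'}2}\gamma(\alpha')\gamma(\beta')\mathcal R(\alpha',\beta';l)$$
*with an error $O\big(X^{0.96}q^\epsilon(el(1+|\alpha|+|\beta|))^C\big)$.*

*Proof.* Call a function of $z=(z_1,z_2,\dots)$ on a tube domain *moderate* if it is holomorphic and $\ll q^\epsilon(el(1+|z|))^C$. By Bochner's theorem [13, Theorem 2.5.10], a function holomorphic on a connected open tube extends to its convex hull. If the base of the tube is bounded, a moderate function remains moderate. Indeed, after division by a suitable polynomial without zeros on the hull, it becomes a bounded function $F$. The extension of $F$ takes no new value $c$, because $1/(F-c)$ also extends.

Let $\sigma(n)=\sum_{n_1n_2=n}n_1^{-s_1}n_2^{-s_2}$. By (3.7),
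$$Z(s_1,s_2,w):=\sum_{x\in\mathcal D_q}\frac{\chi_x(l)L(s_1,\chi_{ex})L(s_2,\chi_{ex})}{x^w}=\frac1{2\zeta(2w)}\sum_\pm Z_\pm(s_1,s_2,w,w),$$
where
$$Z_\pm(s_1,s_2,w,u)=\sum_n\sigma(n)\chi_e(n)L(u,\psi_{\pm ln})\prod_{p\mid qln}\frac{1-\psi_{\pm ln}(p)p^{-w}}{1-p^{-2w}}.$$
We keep $\mathrm{Re}\,w>0.55$ and all real parts below $5$. We claim that
$$(u-1)\prod_{i=1,2}(s_i-1)(s_i+u-\tfrac32)\cdot Z_\pm\tag{3.8}$$
is moderate in each of the regions

(A) $\mathrm{Re}\,s_i>3$ and $\mathrm{Re}\,u>-1$;

(B) $\mathrm{Re}\,s_i>0.51$ and $\mathrm{Re}\,u>1.01$;

(C) $\mathrm{Re}(s_i+u)>1.01$ and $-1<\mathrm{Re}\,u<-0.01$.

In (A) the series converges absolutely, by the convexity bound.

In (B), write $n=n'n''$, where $n'$ is the product of the primes $p\nmid2l$ which divide $n$ exactly once. The numbers $n''$ are powerful away from $2l$, so $\sum(n'')^{-0.51+\epsilon}\ll l^\epsilon$. Fix $n''$ and the class of $n'$ modulo $8$. Then $\psi=\psi_{\pm ln}$ has conductor $fn'$, with $f\le4ln''$ fixed. Also $\psi(k)$ equals $(\frac{n'}{k^*})$ times a factor in $\{0,\pm1\}$ independent of $n'$, where $k^*$ is the odd part of $k$. Expand
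$$L(u,\psi)=\sum_k\frac{\psi(k)}{k^u},\qquad\prod_{p\mid qln}\Big(1-\frac{\psi(p)}{p^w}\Big)=\sum_{g\mid qln''}\frac{\mu(g)\psi(g)}{g^w},$$
and detect the class of $n'$ by characters. The sum over $n'$ becomes
$$\sum_{(n',2ln'')=1}\mu^2(n')\sigma(n')\xi(n')\prod_{p\mid n',\ p\nmid q}(1-p^{-2w})^{-1},$$
where $\xi$ is the product of $\chi_e$, the symbol $(\frac{\cdot}{(gk)^*})$, and a character modulo $8$. This sum is $L(s_1,\xi^*)L(s_2,\xi^*)$ times a holomorphic function of size $O((egkln'')^\epsilon)$, where $\xi^*$ is the primitive character inducing $\xi$.

Write $k=2^vk_0k_1^2$ with $k_0$ square-free and $k_0k_1$ odd. Different $k_0$ give different $\xi^*$, of conductor at most $8egk_0$. By Cauchy–Schwarz and (3.6), the sum over $k$, multiplied by $(s_1-1)(s_2-1)$, converges and is
$$\ll(eg)^{1/2+\epsilon}(ln'')^\epsilon(|s_1|+|s_2|)^C.$$
Since $\mathrm{Re}\,w>0.55$, the sum over $g$ costs $(qln'')^\epsilon$. Summing over $n''$ proves the claim in (B).

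In (C), the functional equation expresses $L(u,\psi)$ as $(fn')^{1/2-u}L(1-u,\psi)$ times a holomorphic factor of polynomial growth, which depends only on $u$ and the sign $\pm$. The argument for (B) then applies with $s_i+u-\frac12$ and $1-u$ in place of $s_i$ and $u$.

The union of the three regions is connected, and its convex hull contains the region $\mathrm{Re}\,s_i>0.8$, $\mathrm{Re}\,u>0.55$. So (3.8) is moderate there, and we may put $u=w$. Now consider
$$Z^*(\alpha,\beta,v)=\sum_{x\in\mathcal D_q}\frac{\chi_x(l)\Lambda(\alpha,ex)\Lambda(\beta,ex)}{x^v}=\gamma(\alpha)\gamma(\beta)e^{\frac{\alpha+\beta}2}Z\Big(\tfrac12+\alpha,\tfrac12+\beta,v-\frac{\alpha+\beta}2\Big),$$
and let $\Pi$ be the product of the four linear forms $v-1-(\pm\alpha\pm\beta)/2$. We have shown that $\Pi Z^*$ is moderate for
$$0.3<\mathrm{Re}\,\alpha,\ \mathrm{Re}\,\beta<0.4,\qquad0.95<\mathrm{Re}\,v<4.$$
By absolute convergence it is moderate for $|\mathrm{Re}\,\alpha|,|\mathrm{Re}\,\beta|<0.4$ and $3<\mathrm{Re}\,v<4$, where it is even in each of $\alpha$ and $\beta$. It is therefore also moderate in the image of the displayed region under $(\alpha,\beta)\mapsto(-\alpha,-\beta)$. Taking the convex hull again, we find that it is moderate for
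$$|\mathrm{Re}\,\alpha|,\ |\mathrm{Re}\,\beta|<0.4,\qquad|\mathrm{Re}(\alpha-\beta)|<0.1,\qquad0.95<\mathrm{Re}\,v<4.$$

When $\mathrm{Re}\,s_i>3$, formula (3.7) shows that $Z$ has residue $c_q\mathcal R(s_1-\frac12,s_2-\frac12;l)$ at $w=1$. By analytic continuation this gives the residue of $Z^*$ at $v=1+(\alpha+\beta)/2$. The other three residues follow by evenness. The lemma results from Mellin inversion, on moving the line to $\mathrm{Re}\,v=0.96$. ∎

We use these mean values to decompose one mollified central value. Fix $j$, and let $a$ be the least element of $S_j$. Write $d,\theta,y,M,X$ for $d_j,\theta_j,y_j,M_j,X_a$. The *kernel* of $n$ is the square-free number $n_0$ such that $n/n_0$ is a square.

**Lemma 3.4.** *If $\theta$ is small, then $\langle|L(\frac12,\chi_d)M|^2\rangle\ll\theta^{-3}$, and*
$$L(\tfrac12,\chi_d)M=B+\mathcal E+G^\sharp M,\qquad\text{where}\quad B\gg\theta^{-1}\quad\text{and}\quad\langle|\mathcal E|\rangle\ll\theta^{-4/5}.$$
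*Here $G^\sharp MW_j$ is a Dirichlet polynomial in $\chi_d$ of length $X^{1/2}$, supported on integers whose kernel exceeds $y$. The implied constants do not depend on $\theta_1,\dots,\theta_J$.*

*Proof.* Put $\eta=\theta^{3/4}$ and $N=X^{1/2-\eta}$. For small $\theta$, the length of $M^2W$ is at most $X^\eta/y^2$.

Fix an even smooth function $\phi\ge0$ supported in $[-1,1]$, with integral $1$, and put $K(s)=\int\phi(v)y^{vs}\,dv$. All integrals below are over the line $\mathrm{Re}\,s=1/\log X$. There $\lambda=|s|\log y\ge\theta$, and $K(s)$ decays faster than any power of $1+\lambda$. Since $\Lambda$ and $K$ are even,
$$L(\tfrac12,\chi_d)=\frac1{\pi i}\int L(\tfrac12+s,\chi_d)\gamma(s)d^{s/2}K(s)\frac{ds}s.\tag{3.9}$$
We compare this with
$$G=\frac1{\pi i}\int L(\tfrac12+s,\chi_d)N^sK(s)\frac{ds}s=2\sum_n\frac{\chi_d(n)}{\sqrt n}V(n),\qquad V(n)=\int_{Ny^v>n}\phi(v)\,dv.$$
Note that $0\le V\le1$, that $V(n)=1$ for $n\le N/y$, and that $V(n)=0$ for $n\ge Ny$.

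Write $G=G^\flat+G^\sharp$, where $G^\sharp$ contains those $n$ in which some prime $p>y$ occurs to an odd power. Since $M$ and $W_j$ involve only primes up to $y$, the assertion about $G^\sharp MW_j$ is clear. Put
$$B=2\sum_{p\mid n\Rightarrow p>y}\frac{\chi_d(n^2)V(n^2)}n\ \ge\ \log(X^{1/5})\prod_{p\le y\text{ or }p\mid d}\Big(1-\frac1p\Big)\gg\theta^{-1}.$$
Then $\mathcal E=(L(\frac12,\chi_d)-G)M+(G^\flat M-B)$.

To estimate the averages, we fix all the variables except $x=m_a$, and prove bounds that are uniform in the fixed variables. Put $q=2\prod_{i\ne a}m_i$ and $e=d/x$. Then $x$ runs over $\mathcal D_q$, and $1<e\le y$ by the choice of the $X_i$. Also $q$ is at most a fixed power of $X$. The factors $W_i$ with $a\notin S_i$ are now constant and may be discarded. The remaining factors give a random weight $\mathbb W$ when $\chi_x$ is replaced by $\mathbb X$, and (3.4) applies to it. By Lemma 3.2 the total weight is asymptotic to $c_q\tilde\Phi(1)X\,\mathbb E\mathbb W$. In this model, for $|\mathrm{Re}\,s|\le1/\log y$, Lemma 3.1 gives
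$$\|L_y(\tfrac12+s,\mathbb Y)M-1\|_8\ll(\lambda+\theta)(1+\lambda)^C.\tag{3.10}$$
In the same range, Mertens' theorem and (3.3) give
$$\zeta_y(1+s):=\zeta(1+s)\prod_{p\le y}(1-p^{-1-s})\ll(1+\lambda)^C/\lambda.\tag{3.11}$$

Expand the weight times $M^2$ as $\sum_lc_l\chi_x(l)$, and apply Lemma 3.3 with $|\mathrm{Re}\,\alpha|,|\mathrm{Re}\,\beta|\le4/\log X$. As $e,l\le X^\eta$, the errors total $O(X^{0.97}(1+|\alpha|+|\beta|)^C)$. All prime factors of $el$ are at most $y$, and so
$$\sum_lc_l\mathcal R(\alpha,\beta;l)\ll\big|\mathbb E\big(\mathbb WM^2L_y(\tfrac12+\alpha,\mathbb Y)L_y(\tfrac12+\beta,\mathbb Y)\big)\,\zeta_y(1+2\alpha)\zeta_y(1+2\beta)\zeta_y(1+\alpha+\beta)\big|.$$
Using (3.4), (3.10) and (3.11), we conclude that
$$\langle\Lambda(\alpha,d)\Lambda(\beta,d)M^2\rangle\ll\frac{(1+(|\alpha|+|\beta|)\log y)^C}{|\alpha|\,|\beta|\min_\pm|\alpha\pm\beta|\,(\log y)^3}.$$

Let $\mathrm{Re}\,s=1/\log X$. If $|\mathrm{Im}\,s|\ge1/\log X$, take $\alpha=s$ and $\beta=\bar s$. Otherwise use the last bound on the circles $|\alpha|=2/\log X$ and $|\beta|=4/\log X$, together with the maximum principle. In both cases
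$$\langle|L(\tfrac12+s,\chi_d)M|^2\rangle^{1/2}\ll\theta^{-1/2}(1+\lambda)^C/\lambda.$$
Inserting this in (3.9) and using Minkowski's inequality, we obtain the first assertion of the lemma. Since $\gamma(s)d^{s/2}-N^s\ll\eta|s|\log X$, we obtain in the same way
$$\langle|(L(\tfrac12,\chi_d)-G)M|^2\rangle^{1/2}\ll\eta\,\theta^{-3/2}\log(1/\theta)\ll\theta^{-4/5}.$$

Finally, $(G^\flat M-B)^2W$ has length at most $X^{1-\eta}$. By Lemma 3.2 and (3.4), the weighted mean of $(G^\flat M-B)^2$ is $\ll\|G^\flat M-B\|_4^2+o(1)$, where the norm is taken in the model. There we have
$$G^\flat M-B=\frac1{\pi i}\int\big(L_y(\tfrac12+s,\mathbb Y)M-1\big)\,\zeta_y(1+2s)\prod_{\substack{p>y\\ \mathbb Y(p)=0}}(1-p^{-1-2s})\,N^sK(s)\frac{ds}s.$$
For $p>y$ the probability that $\mathbb Y(p)=0$ is at most $1/p$, so the product over $p$ has bounded $L^8$ norm. By (3.10) and (3.11), $\|G^\flat M-B\|_4\ll\log(1/\theta)$. This completes the proof. ∎

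The term $G^\sharp M$ is not small. However, the next lemma shows that it averages to almost zero over any set defined by the other $d_i$.

**Lemma 3.5.** *Let $2\le U,Z,y\le X$, and put $\Delta=\min(U,Z,y)$. Let*
$$Q(d)=\sum_{n\le\sqrt X}\frac{c(n)\chi_d(n)}{\sqrt n},$$
*where $c(n)\in[-1,1]$ vanishes unless the kernel of $n$ exceeds $y$. Then, for any functions $F_1,F_2,F_3$ with values in $[-1,1]$,*
$$\sum_{x\le X}\sum_{u\le U}\sum_{z\le Z}F_1(u,z)F_2(x,z)F_3(x,u)Q(xuz)\ll X^{1+\epsilon}UZ\Delta^{-1/16},$$
*where $x$, $u$ and $z$ are odd and square-free.*

*Proof.* By Cauchy–Schwarz in $x$ and $u$, the square of the sum is at most
$$XU\sum_{z,z'}\sum_{x,u}F_2(x,z)F_2(x,z')F_1(u,z)F_1(u,z')\sum_{n,n'}\frac{c(n)c(n')}{\sqrt{nn'}}\chi_z(n)\chi_{z'}(n')\chi_{xu}(nn').$$
It suffices to show that the expression following $XU$ is $\ll X^{1+\epsilon}UZ^2\Delta^{-1/8}$. Write $nn'=hg^2$ with $h$ square-free, and put $H=\Delta^{1/4}$.

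Consider first the terms with $h>H$. Fix $z$, $z'$ and $g$, and restrict $h$ to a dyadic range $h\asymp H'$, where $H\le H'\le X$. These terms contribute
$$\ll\frac{X^\epsilon}{g\sqrt{H'}}\sum_{h\asymp H'}\Big|\sum_x\alpha_x\chi_x(h)\Big|\,\Big|\sum_u\beta_u\chi_u(h)\Big|,$$
where $\alpha_x$ and $\beta_u$ are bounded by $1$ and do not depend on $h$. By Cauchy–Schwarz and (3.5), this is
$$\ll g^{-1}X^{1+\epsilon}U\Big(\frac1{H'}+\frac1U\Big)^{1/2}.$$
Summing over $H'$, $g$, $z$ and $z'$ gives the required bound.

For the terms with $h\le H$, fix $x$, $u$ and $z'$ instead. The sum over $n$ and $n'$ takes the form $\sum_nb(n)\chi_z(n)$. Write $n=n_0n_1^2$, where $n_0>y$ is the kernel. Given $n_0$ and $h$, the kernel of $n'$ is determined, and it is at least $n_0/h$. Hence
$$b(n)\ll\frac{H^{3/2}\log X}{n_0n_1}.$$
Fix $n_1$ and a dyadic range $n_0\asymp N_0$. By Cauchy–Schwarz and (3.5),
$$\sum_z\Big|\sum_{n_0\asymp N_0}b(n_0n_1^2)\chi_z(n_0)\Big|\ll\frac{X^\epsilon ZH^{3/2}}{n_1}\Big(\frac1{N_0}+\frac1Z\Big)^{1/2}\ll\frac{X^\epsilon Z\Delta^{-1/8}}{n_1}.$$
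Summing over the remaining variables again gives the required bound. ∎

We now prove (ii). Let $\mathcal A_j$ be the set on which $|L(\frac12,\chi_{d_j})M_j|\ge1$, and note that this condition depends only on $d_j$. Let $F$ be the indicator function of $\mathcal A_1\cap\dots\cap\mathcal A_{j-1}$, with $F=1$ if $j=1$.

Choose two elements $b,c$ of $S_j$ other than $a$, and fix all the variables except $m_a,m_b,m_c$. For $i\ne j$ we have $|S_i\cap S_j|\le2$, so $d_i$ omits at least one of these three variables. Each condition of admissibility involves at most two variables. Therefore $\Phi(\mathbf m)F\prod_{i\ne j}W_i$, extended by zero to inadmissible tuples, factors as
$$F_1(m_b,m_c)F_2(m_a,m_c)F_3(m_a,m_b),$$
where the product of the sup norms is at most $X_r^{\theta_0/32}$. Apply Lemma 3.5 to the polynomial $G^\sharp M_jW_j$ of Lemma 3.4. Since $\Delta\ge X_r^{\theta_0}$, we find from (i) that
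$$\langle FG^\sharp M_j\rangle\ll X_1^\epsilon X_r^{-\theta_0/32}=o(1).$$
Lemma 3.4 now gives
$$\langle F\,L(\tfrac12,\chi_{d_j})M_j\rangle\ge c_0\theta_j^{-1}\langle F\rangle-C\theta_j^{-4/5}-o(1),\tag{3.12}$$
where $c_0>0$ and $C$ are independent of $\theta_1,\dots,\theta_J$.

We choose the $\theta_j$ in turn, starting from $\delta_0=1$. Suppose that $\langle F\rangle\ge\delta_{j-1}$, where $\delta_{j-1}>0$ depends only on the constants already chosen. Take $\theta_j$ so small that the right side of (3.12) exceeds $2$. The tuples outside $\mathcal A_j$ contribute at most $1$ to the left side. By Cauchy–Schwarz and Lemma 3.4,
$$1\le\langle F1_{\mathcal A_j}\rangle\,\langle|L(\tfrac12,\chi_{d_j})M_j|^2\rangle\le C\theta_j^{-3}\langle F1_{\mathcal A_j}\rangle.$$
So we may take $\delta_j=\theta_j^3/C$, and (ii) holds with $\delta=\delta_J$.

It remains to prove (iii). For an interval $I\subset(1,y_j]$, put $P(I)=\sum_{p\in I}\chi_{d_j}(p)/\sqrt p$. Averaging over $m_a$ as before, we find from Lemma 3.2, (3.4) and (3.2) that
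$$\langle P(I)^2\rangle\ll\Big(1+\sum_{p\in I}\frac1p\Big)^2.$$
Let $T$ be a large constant. By Chebyshev's inequality, outside a set of measure $O_{\theta_0}(T^{-2})$ we have, for every $j$,
$$|P((y_0,y_j])|\le T\qquad\text{and}\qquad|P(I_i)|\le T(i+1)^{2/3}\quad(i\ge0),$$
where the intervals $I_i$ are formed with either $y=y_0$ or $y=y_j$. Choose $T$ so that the exceptional set has measure at most $\delta/2$. Away from it, (3.1) gives
$$W_j\ll_TL_{y_0}(\tfrac12,\chi_{d_j})^{k_j},\qquad M_j\ll_TL_{y_j}(\tfrac12,\chi_{d_j})^{-1}\ll_{T,\theta_0}L_{y_0}(\tfrac12,\chi_{d_j})^{-1}.$$
This proves (iii), and with it Theorem 2.
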